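\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\pf{\noindent{\textit{Proof :} }}
\def\qed{\hfill{Q.E.D.}\smallskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SM}{{\mathbb S}M}
\newcommand{\Db}{\overline{D}}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\G}{\mathcal G}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Small Dirac Eigenvalues on Minimal Hypersurfaces]
{Small Dirac Eigenvalues on Embedded Minimal Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The round spheres $S^3$, $S^5$ and $S^7$ are shown to contain closed embedded
minimal hypersurfaces with arbitrarily many Dirac eigenvalues arbitrarily close
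to zero, which disproves the spinorial Yau conjecture. The main tool is a
variational construction of embedded minimal hypersurfaces which become
orthogonal, in the limit, to a given Killing field. It also produces connected
embedded minimal hypersurfaces which equidistribute in these spheres.
\end{abstract}


\maketitle

\section{Introduction}

Let $\Sigma^n$ bound a compact spin manifold of nonnegative scalar curvature,
and suppose that its normalized mean curvature $H$ is nonnegative. Hijazi,
Montiel and Zhang \cite[Theorem 6]{HMZ} proved that the lowest nonnegative
eigenvalue of the Dirac operator of $\Sigma$ satisfies
$\lambda_1\ge\frac n2\inf H$, and that equality forces the enclosed domain to be
Ricci flat. This estimate is modelled on Euclidean space. Its hyperbolic
counterpart was found soon afterwards in \cite{HMR}.

The spherical counterpart has remained open. Its basic case is that of a closed
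embedded minimal hypersurface of the unit sphere $S^{n+1}$, with the induced spin
structure. Here the theorem just quoted and B\"ar's upper bound \cite{Ba} give
$0<\lambda_1\le n/2$. Ginoux, Habib and Raulot \cite[p.~81]{GHR} pointed out the
analogy between equality in the upper bound and Yau's conjecture
\cite[Problem 100]{Y}, according to which the first positive eigenvalue of the
Laplacian of such a hypersurface is $n$. For the Laplacian, Choi and Wang
\cite{CW} obtained the universal lower bound $n/2$.

Very recently, Ge and Yang \cite{GY} and, for surfaces, Zhao \cite{Z} proved that
the equality $\lambda_1=n/2$ implies Yau's conjecture. Ge and Yang established
this equality for all minimal isoparametric hypersurfaces and conjectured it in
general \cite[Conjecture 1.6]{GY}; see also \cite[Problem 1.5]{Z} and the earlier
preprint \cite{Mo}. We refer to this statement as the spinorial Yau conjecture.

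In this paper we show that it is false, and that it stays false if $n/2$ is
replaced by any positive lower bound. For $n=2,4,6$ and every $k\ge1$ we prove
(see Theorem \ref{main}) that
$$
\inf_\Sigma\lambda_k(\Sigma)=0,
$$
where $\Sigma$ runs over the smooth closed connected embedded minimal
hypersurfaces of $S^{n+1}$. Thus the absence of harmonic spinors given by
\cite{HMZ} is the optimal universal statement, and the Choi--Wang inequality has
no analogue for the Dirac operator.

The hypersurfaces come from a general existence result (see Theorem
\ref{limit}). If $K$ is a Killing field without zeros on a closed Riemannian
manifold, there are embedded minimal hypersurfaces which fill the manifold with
limiting density proportional to $1/|K|$, and whose tangent spaces converge in
measure to the distribution $K^\perp$. This distribution need not be integrable.
When it is not, a spinor oscillating in the direction of $K$ behaves along the
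hypersurfaces as if it were coupled to a magnetic field. Magnetic zero modes of
Aharonov--Casher type \cite{AC} then give the small eigenvalues.

We close with two further applications. In any closed spin three-manifold, each
nonzero value of the twist of $K^\perp$ is a limit of Dirac eigenvalues of these
surfaces (see Theorem \ref{twist}). It follows that the Dirac spectra of embedded
minimal surfaces in $S^3$ can become dense in the real line (see Theorem
\ref{dense}). Secondly, a Killing field of constant length gives embedded minimal
hypersurfaces which equidistribute (see Theorem \ref{equi}).

We do not decide Yau's conjecture for the Laplacian. Our eigenvalue results do
not cover odd $n$, and for even $n\ge8$ the hypersurfaces may have a singular set
of codimension at least seven (see Remark \ref{sing}).

\section{Preliminaries}

Throughout, $(M,\langle\;,\;\rangle)$ is a closed connected Riemannian manifold
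of dimension $n+1\ge3$, with Levi-Civita connection $\nb$ and volume measure
$dM$. We write $\G$ for the compact manifold of unoriented tangent hyperplanes of
$M$, and $|\Sigma|=\Hn(\Sigma)$ for the area of a hypersurface.

In this section $M$ is spin and $n$ is even. We use the conventions of
\cite[Section 2]{HMZ}. The spinor bundle $\SM$ carries the connection $\nb$ and
the skew-Hermitian Clifford multiplication $\gamma$, which we extend complex
linearly. For a hyperplane $\Pi\subset T_xM$ with orthonormal basis
$e_1,\dots,e_n$ and a spinor field $\psi$, put
$$
\Db_\Pi\psi=\sum_{l=1}^n\gamma(e_l)\nb_{e_l}\psi\;\in\;\mathbb S_xM .
$$
This does not depend on the basis, and it is continuous in $\Pi\in\G$. If
$\pr_\Pi$ is the orthogonal projection onto $\Pi$ and $f$ is a complex function,
then
\begin{equation}\label{leibniz}
\Db_\Pi(f\psi)=f\,\Db_\Pi\psi+\gamma(\pr_\Pi\nb f)\psi .
\end{equation}

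Let $\Sigma\subset M$ be a closed hypersurface with unit normal field $N$, shape
operator $A=-\nb N$ and mean curvature $H=\frac1n\operatorname{trace}A$. Since
$n$ is even, $\SM_{|\Sigma}$ is the spinor bundle of the induced spin structure.
Its Clifford multiplication and connection are
\begin{equation}\label{gauss}
\gamma^\Sigma(X)=\gamma(X)\gamma(N),\qquad
\nabla_X=\nb_X-\tfrac12\gamma^\Sigma(AX),
\end{equation}
and its Dirac operator $D$ satisfies (see \cite[Section 2]{HMZ})
\begin{equation}\label{extr}
D\psi=\frac n2H\psi-\gamma(N)\Db_{T\Sigma}\psi,\qquad
D\gamma(N)=-\gamma(N)D .
\end{equation}
By the second identity the spectrum of $D$ is symmetric about zero. We denote
the nonnegative eigenvalues, repeated according to multiplicity, by
$\lambda_1(\Sigma)\le\lambda_2(\Sigma)\le\cdots$.

Now let $K$ be a vector field without zeros on $M$. We associate with it the
measure
$$
d\mu_K=\frac{dM}{|K|}.
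$$
We say that a sequence of hypersurfaces $\Sigma_r$ {\it converges to} $K^\perp$
if, for every continuous function $F$ on $\G$,
\begin{equation}\label{conv}
\lim_{r\to\infty}\frac1{|\Sigma_r|}\int_{\Sigma_r}F(T_x\Sigma_r)\,d\Hn(x)
=\frac1{\mu_K(M)}\int_MF\big(K(x)^\perp\big)\,d\mu_K(x).
\end{equation}
This is convergence of the normalized varifolds. The right-hand side does not
change when $K$ is multiplied by a nonzero constant.

On a minimal hypersurface, (\ref{extr}) involves the tangent spaces but not the
shape operator. For this reason the weak convergence (\ref{conv}) is enough to
produce eigenvalues.

\begin{proposition}\label{transfer}
Let $\Sigma_r$ be smooth closed two-sided embedded minimal hypersurfaces
converging to $K^\perp$. Let $a\in\R$ and $\eps>0$. Suppose that
$W\subset\Gamma(\SM)$ is a complex subspace of dimension $k$ such that
\begin{equation}\label{test}
\int_M|\Db_{K^\perp}\psi-a\psi|^2\,d\mu_K<\eps^2\int_M|\psi|^2\,d\mu_K
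\qquad\text{for all }\psi\in W\setminus\{0\}.
\end{equation}
Then, for all large $r$, the Dirac operator of $\Sigma_r$ has at least $k$
eigenvalues in $(a-\eps,a+\eps)$, counted with multiplicity.
\end{proposition}

\pf Consider on $W$ the Hermitian forms
$$
q_r(\psi)=\frac1{|\Sigma_r|}\int_{\Sigma_r}
\Big(|\Db_{T\Sigma_r}\psi-a\psi|^2-\eps^2|\psi|^2\Big)\,d\Hn .
$$
By (\ref{conv}) and (\ref{test}) they converge to a negative definite form. As
$W$ is finite dimensional, $q_r$ is negative definite for large $r$. In
particular, restriction to $\Sigma_r$ is then injective on $W$.

On $\Sigma_r$ the endomorphism $U=(1-\gamma(N))/\sqrt2$ is unitary. Since $H=0$,
identities (\ref{extr}) give
$$
\sqrt2\,DU=(1+\gamma(N))D=-(1+\gamma(N))\gamma(N)\Db_{T\Sigma_r}
=\sqrt2\,U\Db_{T\Sigma_r}.
$$
Hence $\|(D-a)\xi\|_{L^2}<\eps\|\xi\|_{L^2}$ for every nonzero $\xi$ in the
$k$-dimensional space $U(W_{|\Sigma_r})$. If $D$ had fewer than $k$ eigenvalues
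in $(a-\eps,a+\eps)$, one such $\xi$ would be orthogonal to all the corresponding
eigenspinors, and would satisfy the opposite inequality.

\qed

\section{Domains congruent to their complement}

No spin structure or parity of $n$ is needed in this section or the next. Let
$K$ be a Killing field without zeros whose flow $\Phi_t$ satisfies
$\Phi_{2\pi}=\mathrm{id}$. Each orbit is an embedded circle, with least period
$2\pi/q$ for some integer $q\ge1$. Since $M$ is compact and $K$ has no zeros, the
periods are bounded away from zero, so only finitely many $q$ occur. Call a
positive integer $d$ {\it admissible} if it is a multiple of all of them.

For admissible $d$, let
$$
\sigma=\Phi_{\pi/d}.
$$
This defines an isometric action of $G=\Z/2d\Z$. If $\sigma^l$ fixes a point of
least period $2\pi/q$, then $l$ is a multiple of $2d/q$, which is even.
Therefore {\it odd powers of $\sigma$ have no fixed points}.

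Denote by $P(E)$ the perimeter of a measurable set $E\subset M$, and identify
sets which differ by a null set. We shall minimize $P$ in the class
$$
\mathcal C_d=\{E\subset M\;:\;P(E)<\infty,\quad\sigma(E)=M\setminus E\}.
$$
When $G$ acts freely, this amounts to minimizing area in a mod $2$ homology class
of $M/G$. For lens spaces this is a classical source of one-sided minimal
surfaces; see \cite{BW} for the topology and \cite{BK} for a recent discussion.
What matters here is the behaviour of the minimizers as $d\to\infty$.

We use the following standard properties of the perimeter (see
\cite[Chapter 3]{AFP}). It is lower semicontinuous for $L^1$ convergence, and
sequences with bounded perimeter have $L^1$ convergent subsequences. It satisfies
$P(E)\le\Hn(\partial E)$, where $\partial E$ is the topological boundary, and
\begin{equation}\label{submod}
P(E\cup F)+P(E\cap F)\le P(E)+P(F).
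\end{equation}
We also use the regularity theorem in codimension one (\cite{Fe},
\cite[Theorem 37.7]{Si}). It states that if $E$ minimizes perimeter in a
neighbourhood of each point, then the support $\Sigma$ of its perimeter measure
is a smooth embedded minimal hypersurface outside a closed singular set, and
$P(E)=|\Sigma|$. The singular set is empty if $n\le6$, and has Hausdorff
dimension at most $n-7$ otherwise.

\begin{proposition}\label{upper}
The class $\mathcal C_d$ is not empty and, as $d\to\infty$ through admissible
values,
\begin{equation}\label{upperbound}
\limsup\;\frac\pi d\,\inf_{E\in\mathcal C_d}P(E)\le\mu_K(M).
\end{equation}
\end{proposition}

\pf Fix $\delta>0$. Let $O$ be the orbit of a point $x_0$, with least period
$2\pi/q$. In a thin tube around $O$, write the nearest point projection onto $O$
as $x\mapsto\Phi_{\theta(x)}(x_0)$. This defines a smooth function $\theta$ with
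values in $\R/\frac{2\pi}q\Z$. Since the $\Phi_t$ are isometries preserving $O$,
$$
\theta\circ\Phi_t=\theta+t .
$$
At the points of $O$ the differential of $\theta$ vanishes on $K^\perp$ and takes
the value $1$ on $K$, so that $|\nb\theta|=1/|K|$ there. Hence $O$ has an
invariant open tubular neighbourhood, with smooth boundary, such that $\theta$ is
smooth on its closure and satisfies there
$$
|\nb\theta|\le\frac{1+\delta}{|K|}.
$$

Cover $M$ by finitely many such tubes $U_1,\dots,U_L$, with functions
$\theta_1,\dots,\theta_L$. These data do not depend on $d$. The sets
$V_l=U_l\setminus(U_1\cup\dots\cup U_{l-1})$ are invariant under the flow and form
a partition of $M$. For admissible $d$ the functions $\sin(d\cdot\theta_l)$ are
well defined, and they change sign under $\sigma$. Put
$$
E=\bigcup_{l=1}^L\{x\in V_l:\sin(d\cdot\theta_l(x))>0\},\qquad
Z_l=\{x\in V_l:\sin(d\cdot\theta_l(x))=0\}.
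$$
Then $\sigma(E)=M\setminus E$ up to a null set, and
$\partial E\subset\bigcup_l(Z_l\cup\partial U_l)$.

Reduce $\theta_l$ to a map from $V_l$ to the circle $\R/\frac\pi d\Z$. All its
level sets are images of $Z_l$ under the flow, and so they have the same area.
The coarea formula gives
$$
\frac\pi d\,\Hn(Z_l)=\int_{V_l}|\nb\theta_l|\,dM\le(1+\delta)\mu_K(V_l).
$$
Consequently $E\in\mathcal C_d$ and
$$
\frac\pi d\,P(E)\le(1+\delta)\mu_K(M)+\frac\pi d\sum_{l=1}^L\Hn(\partial U_l).
$$
Let first $d\to\infty$ and then $\delta\to0$.

\qed

\begin{proposition}\label{exist}
For each admissible $d$ there are an open set $\Omega_d$ and a compact set
$\Sigma_d=\partial\Omega_d$ such that $M$ is the disjoint union
\begin{equation}\label{split}
M=\Omega_d\cup\Sigma_d\cup\sigma(\Omega_d),
\end{equation}
and $|\Sigma_d|=\inf_{\mathcal C_d}P$. If $n\le6$, then $\Sigma_d$ is a smooth
closed two-sided embedded minimal hypersurface. If $n\ge7$, it is a smooth
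embedded minimal hypersurface outside a closed set of dimension at most $n-7$.
\end{proposition}

\pf The condition $\sigma(E)=M\setminus E$ passes to $L^1$ limits, so there is a
minimizer $E\in\mathcal C_d$. We claim that $E$ minimizes perimeter, without any
constraint, near each point $x\in M$.

The stabilizer $G_x$ consists of even elements, so it preserves $E$. Choose a
ball $B$ centred at $x$ with $g\overline B\cap\overline B=\emptyset$ for all
$g\in G\setminus G_x$. Let $F$ minimize $P$ among all sets which agree with $E$
outside $B$. For $g\in G_x$ the set $gF$ solves the same problem, and by
(\ref{submod}) the union of two solutions is a solution. Replacing $F$ by
$\bigcup_{g\in G_x}gF$, we may thus assume that $F$ is $G_x$-invariant.

Define a set $E'$ as follows. In $gB$ it agrees with $gF$ if $g$ is even, and
with the complement of $gF$ if $g$ is odd. Outside these balls it agrees with
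$E$. This is consistent because $F$ is $G_x$-invariant and the elements of $G_x$
are even. We have $E'\in\mathcal C_d$. The distinct balls $gB$ have disjoint
closures, and so
$$
0\le P(E')-P(E)=[G:G_x]\,\big(P(F)-P(E)\big).
$$
Hence $P(E)\le P(F)$, which proves the claim.

Let $\Sigma_d$ be the support of the perimeter measure of $E$. It is
$\sigma$-invariant, and the regularity theorem applies to it. The characteristic
function of $E$ is almost everywhere constant on each component of
$M\setminus\Sigma_d$. Let $\Omega_d$ be the union of the components on which it
equals $1$. Then $\sigma(\Omega_d)$ is the union of the other components, which
gives (\ref{split}). Every neighbourhood of a point of $\Sigma_d$ meets both
$\Omega_d$ and $\sigma(\Omega_d)$. So $\Sigma_d=\partial\Omega_d$, and near each
regular point $\Omega_d$ lies on exactly one side of $\Sigma_d$.

\qed

\section{Minimal Hypersurfaces along a Killing Field}

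By (\ref{split}), the hypersurface $\Sigma_d$ meets every orbit segment of
duration $\pi/d$. This gives a lower bound for its area which matches
(\ref{upperbound}), and the two bounds together determine the limit.

\begin{theorem}\label{limit}
Let $K$ be a Killing field without zeros on a closed connected Riemannian
manifold $M^{n+1}$. Then there is a sequence of closed embedded minimal
hypersurfaces of $M$, each bounding an open set, which converges to $K^\perp$ and
whose areas tend to infinity. They are smooth if $n\le6$, and smooth outside
closed sets of dimension at most $n-7$ otherwise.

If $\Phi_{2\pi}=\mathrm{id}$, the hypersurfaces $\Sigma_d$ of Proposition
\ref{exist} form such a sequence, and
\begin{equation}\label{area}
\lim_{d\to\infty}\frac{|\Sigma_d|}d=\frac1\pi\int_M\frac{dM}{|K|}.
\end{equation}
\end{theorem}

\pf Suppose first that $\Phi_{2\pi}=\mathrm{id}$. Let $m_d$ be the restriction of
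$\frac\pi d\Hn$ to $\Sigma_d$. Propositions \ref{upper} and \ref{exist} say that
\begin{equation}\label{mass}
\limsup_{d\to\infty}m_d(M)\le\mu_K(M).
\end{equation}
For a hyperplane $\Pi\subset T_xM$ with unit normal $N$, put
$$
c(\Pi)=\frac{|\langle K(x),N\rangle|}{|K(x)|}\in[0,1].
$$
This is a continuous function on $\G$, equal to $1$ only when $\Pi=K(x)^\perp$.
On the regular part of $\Sigma_d$ we write $c(y)=c(T_y\Sigma_d)$.

Consider the map
$$
\Sigma_d\times[0,\pi/d]\longrightarrow M,\qquad (y,t)\longmapsto\Phi_t(y).
$$
It is onto. Indeed, if $x\notin\Sigma_d$, then one of the points $x$ and
$\Phi_{-\pi/d}(x)$ lies in $\Omega_d$ and the other in $\sigma(\Omega_d)$, so the
orbit segment joining them meets $\Sigma_d$. The singular points of $\Sigma_d$
sweep out a null set. At a regular point the Jacobian of the map is
$c(y)|K(y)|$, because $\Phi_t$ is an isometry which preserves $K$. As $|K|$ is
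constant along the orbits, the area formula gives, for each continuous function
$u\ge0$ on $M$,
$$
\int_Mu\,d\mu_K\le\int_{\Sigma_d}\int_0^{\pi/d}u(\Phi_t(y))\,c(y)\,dt\,d\Hn(y).
$$
Using the uniform continuity of $u$ and (\ref{mass}), we get
\begin{equation}\label{lower}
\int_Mu\,d\mu_K\le\liminf_{d\to\infty}\int u\,c\,dm_d
\le\liminf_{d\to\infty}\int u\,dm_d .
\end{equation}

Take $u=1$ and compare with (\ref{mass}). This shows that $m_d(M)\to\mu_K(M)$,
which is (\ref{area}), and that
\begin{equation}\label{tilt}
\int(1-c)\,dm_d\longrightarrow0 .
\end{equation}
Next apply (\ref{lower}) to $u$ and to $1-u$, where $0\le u\le1$. Since the total
masses converge, it follows that $m_d\to\mu_K$ weakly.

Now let $F$ be continuous on $\G$ and let $\delta>0$. By compactness there is a
constant $C$ such that
$$
|F(\Pi)-F(K(x)^\perp)|\le\delta+C\,(1-c(\Pi))
$$
for all $x\in M$ and all hyperplanes $\Pi\subset T_xM$. Together with
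(\ref{tilt}) and the weak convergence of $m_d$, this gives
$$
\int F(T_x\Sigma_d)\,dm_d(x)\longrightarrow\int_MF(K(x)^\perp)\,d\mu_K(x).
$$
Dividing by the total masses, we obtain (\ref{conv}).

For a general $K$, the closure of its flow in the compact Lie group of isometries
of $M$ is a torus. The generators of closed one-parameter subgroups are dense in
the Lie algebra of a torus. Hence $K$ is a uniform limit of Killing fields $K_r$
without zeros, each of which has a $2\pi$-periodic flow after multiplication by a
constant. The probability measures on $\G$ defined by the right-hand side of
(\ref{conv}) for $K_r$ converge weakly to the one for $K$. Weak convergence of
probability measures on $\G$ is metrizable, so a diagonal sequence has the
required properties.

\qed

\section{Small Eigenvalues of the Hypersurface Dirac Operator}

We now take $M=S^{n+1}$ with $n=2m\ge2$, regarded as the unit sphere of
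$\R^{n+2}=\C\oplus\C^m$. Write its points as $x=z+w$, with $z\in\C\oplus0$ and
$w\in0\oplus\C^m$. The complex structure of $\R^{n+2}$ is denoted by $J$, to
distinguish it from the scalar $i$ acting on spinors. For each integer $j\ge1$,
$$
K_j=j\,Jz+Jw
$$
is a Killing field without zeros, and its flow is $2\pi$-periodic. Our aim is to
verify (\ref{test}) for $K_j$, with $a=0$ and $j$ large.

Let $\Delta=\Delta^+\oplus\Delta^-$ be the complex spinor module of $\R^{n+2}$.
Its Clifford multiplication is written with a dot, so that $v\cdot v=-|v|^2$.
Apply the Gauss formulas (\ref{gauss}) to $S^{n+1}\subset\R^{n+2}$, with inner
normal $-x$ and with the identity as shape operator (see \cite{Ba}). Spinor
fields on the sphere become maps $\psi:S^{n+1}\to\Delta^+$, with
$$
\gamma(X)\psi=x\cdot X\cdot\psi,\qquad
\nb_X\psi=\partial_X\psi-\tfrac12\gamma(X)\psi .
$$
Therefore
\begin{equation}\label{flat}
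\Db_\Pi\psi=x\cdot\Big(\sum_{l=1}^ne_l\cdot\partial_{e_l}\psi
-\frac n2\,x\cdot\psi\Big).
\end{equation}

We fix a nonzero spinor $s\in\Delta^-$ such that
\begin{equation}\label{pure}
(v+iJv)\cdot s=0\qquad\text{for all }v\in0\oplus\C^m .
\end{equation}
To see that it exists, note that the vectors $v+iJv$ form an isotropic subspace
of $\R^{n+2}\otimes\C$. The elements of a basis of this subspace thus anticommute
and have square zero. Apply to a nonzero half-spinor a longest product of them
which does not annihilate it. The result is a half-spinor satisfying
(\ref{pure}). If it lies in $\Delta^+$, multiply it by a unit vector of
$\C\oplus0$, which anticommutes with every $v+iJv$.

On the open set $\{z\ne0\}$ put $h=|z|$ and $p=z/h$, and let $\alpha$ be the
argument of $z$. Then $x=hp+w$, and the gradients on the sphere are
$$
\nb h=p-hx=|w|^2p-hw,\qquad \nb\alpha=h^{-2}Jz .
$$
The level sets of $\alpha$ are open totally geodesic hemispheres, and $p$ is
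constant on each of them. Their tangent spaces form the distribution
$\Pi_\infty=(Jz)^\perp$, which contains $\nb h$ and $Jw$.

\begin{proposition}\label{zero}
The spinor field
$$
\chi=(1+h)^{-n/2}\,(x+p)\cdot s
$$
has no zeros on $\{z\neq0\}$, and it satisfies
\begin{equation}\label{chi}
\Db_{\Pi_\infty}\chi=0,\qquad \gamma(\nb h-iJw)\chi=0 .
\end{equation}
\end{proposition}

\pf Put $y=x+p=(1+h)p+w$. Then $|y|^2=2(1+h)$, so $\chi$ has no zeros. For an
orthonormal basis $e_1,\dots,e_n$ of $\Pi_\infty$ we have $\partial_{e_l}y=e_l$.
Hence
\begin{align*}
(1+h)^{n/2}\Big(\sum_{l=1}^ne_l\cdot\partial_{e_l}\chi-\frac n2\,x\cdot\chi\Big)
&=-ns-\frac n2\Big(\frac{p-hx}{1+h}+x\Big)\cdot y\cdot s\\
&=-ns-\frac n{2(1+h)}\,y\cdot y\cdot s\;=\;0 .
\end{align*}
By (\ref{flat}) this is the first identity.

For the second one, recall that $p$ is a unit vector orthogonal to $w$ and that
$h^2+|w|^2=1$. Thus
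$$
\nb h\cdot y=(|w|^2p-hw)\cdot\big((1+h)p+w\big)=-|w|^2+(1+h)\,p\cdot w=y\cdot w .
$$
Also $Jw\cdot y=-y\cdot Jw$, because $Jw$ is orthogonal to $y$. By (\ref{pure}),
$$
(\nb h-iJw)\cdot y\cdot s=y\cdot(w+iJw)\cdot s=0 .
$$

\qed

\begin{proposition}\label{modes}
Let $k\ge1$ and $\eps>0$. For all large $j$ there is a $k$-dimensional space of
smooth spinor fields on $S^{n+1}$ which satisfies (\ref{test}) with $K=K_j$ and
$a=0$.
\end{proposition}

\pf Let $W$ be the $k$-dimensional space of spinor fields
$$
\varphi=Q(e^{i\alpha})\,e^{-1/h}\chi,
$$
where $Q$ is a complex polynomial of degree less than $k$. For $\varphi\in W$ put
$\psi_j=e^{ij\alpha}\varphi$. Each derivative of $h$, $p$ and $e^{i\alpha}$ is
bounded by a power of $1/h$, up to a constant. Because of the factor $e^{-1/h}$,
the fields $\varphi$ and $\psi_j$ therefore extend smoothly by zero across
$\{z=0\}$. We shall show that $e^{ij\alpha}W$ is the required space.

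Let $\Pi_j=K_j^\perp$. Since $\pr_{\Pi_j}K_j=0$, on $\{z\neq0\}$ we have
$$
\pr_{\Pi_j}(j\nb\alpha)=h^{-2}\pr_{\Pi_j}(jJz)=-h^{-2}\pr_{\Pi_j}(Jw).
$$
So the large factor $j$ disappears from (\ref{leibniz}), which becomes
\begin{equation}\label{magnetic}
e^{-ij\alpha}\,\Db_{\Pi_j}\psi_j
=\Db_{\Pi_j}\varphi-ih^{-2}\gamma(\pr_{\Pi_j}Jw)\varphi .
\end{equation}
The norm of the right-hand side is at most $Ch^{-2}e^{-1/h}$, where $C$ depends on
$\varphi$ but not on $j$. At each point of $\{z\neq0\}$ we have
$\Pi_j\to\Pi_\infty$. Since $\alpha$ is constant along $\Pi_\infty$, the
right-hand side of (\ref{magnetic}) converges there to
\begin{multline*}
\Db_{\Pi_\infty}\varphi-ih^{-2}\gamma(Jw)\varphi\\
=Q(e^{i\alpha})\,e^{-1/h}
\Big(\Db_{\Pi_\infty}\chi+h^{-2}\gamma(\nb h-iJw)\chi\Big),
\end{multline*}
and this vanishes by (\ref{chi}).

Moreover, $j/|K_j|=(h^2+|w|^2/j^2)^{-1/2}$ increases to $1/h$, and the function
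$h^{-5}e^{-2/h}$ is bounded. By dominated convergence,
$$
\lim_{j\to\infty}\;j\int_{S^{n+1}}
\Big(|\Db_{\Pi_j}\psi_j|^2-\eps^2|\psi_j|^2\Big)\,d\mu_{K_j}
=-\eps^2\int_{S^{n+1}}\frac{|\varphi|^2}h\,dM .
$$
The expressions under the limit are Hermitian forms in $\varphi$ on the fixed
finite dimensional space $W$, and their limit is negative definite. Hence they
are negative definite for all large $j$.

\qed

We can now prove the main result.

\begin{theorem}\label{main}
Let $n\in\{2,4,6\}$. For every integer $k\ge1$ and every $\eps>0$ there is a
smooth closed connected embedded minimal hypersurface $\Sigma$ of the unit sphere
$S^{n+1}$ whose Dirac operator, for the induced spin structure, satisfies
$$
0<\lambda_1(\Sigma)\le\dots\le\lambda_k(\Sigma)<\eps .
$$
In particular, the spinorial Yau conjecture is false in these dimensions.
\end{theorem}

\pf Apply Proposition \ref{modes} with $2k$ in place of $k$, and fix one of the
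integers $j$ which it provides. By Theorem \ref{limit}, the hypersurfaces
$\Sigma_d$ associated with $K_j$ are smooth, embedded and minimal, and they
converge to $K_j^\perp$. By Proposition \ref{transfer}, the Dirac operator of
$\Sigma=\Sigma_d$ has at least $2k$ eigenvalues in $(-\eps,\eps)$ when $d$ is
large.

Frankel's theorem \cite{Fr} says that two closed minimal hypersurfaces of a
closed connected manifold of positive Ricci curvature intersect. So $\Sigma$ is
connected. It bounds a domain which has positive scalar curvature and is not
Ricci flat, so zero is not an eigenvalue, by the equality case of
\cite[Theorem 6]{HMZ}. Since the spectrum is symmetric, at least $k$ eigenvalues
lie in $(0,\eps)$.

\qed

\begin{remark}
On the same hypersurfaces, the first positive eigenvalue of the Laplacian is at
least $n/2$ by \cite{CW}. The implication proved in \cite{GY,Z} is not affected
by Theorem \ref{main}. But its hypothesis fails on some embedded minimal
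hypersurfaces, so it cannot yield Yau's conjecture in general.
\end{remark}

\begin{remark}\label{sing}
For even $n\ge8$ the conclusion persists in the following form: on the regular
part of a suitable $\Sigma_d$ there is a $k$-dimensional space of compactly
supported Lipschitz spinor fields whose nonzero elements satisfy
$\|D\xi\|_{L^2}<\eps\|\xi\|_{L^2}$. Indeed, Proposition \ref{modes}, Theorem
\ref{limit} and (\ref{extr}) give this inequality on a $k$-dimensional space of
restrictions of smooth ambient spinor fields. The singular set is compact and
$\mathcal H^{n-2}$-null, so it is covered by finitely many balls whose radii
satisfy $\sum\rho_l^{\,n-2}<\delta$. By the monotonicity formula, the area of
$\Sigma_d$ in a ball of radius $\rho$ is at most $C\rho^n$. Let $\zeta$ be the
minimum of the usual Lipschitz cut-off functions which vanish on these balls and
equal $1$ outside their doubles. Then
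$\int_{\Sigma_d}\big(|\nabla\zeta|^2+(1-\zeta)^2\big)\le C'\delta$. For small
$\delta$, multiplication by $\zeta$ preserves the strict inequality.
\end{remark}

\section{Dense spectra and equidistributed minimal hypersurfaces}

In dimension three the eigenvalues produced by Theorem \ref{limit} have a simple
geometric meaning. Let $K$ be a Killing field without zeros on $M^3$, and let
$e_1,e_2$ be a local orthonormal frame of $K^\perp$. The {\it twist} of $K^\perp$
is the function
$$
\tau=\frac{|\langle\nb_{e_1}K,e_2\rangle|}{|K|}
=\frac{|\langle[e_1,e_2],K\rangle|}{2|K|}
=\frac{|K^\flat\wedge dK^\flat|}{2|K|^2}.
$$
It is positive exactly where $K^\perp$ is a contact structure.

Instead of explicit spinors we shall use H\"ormander's extension of Lewy's
example of an equation without solutions \cite[Theorem 6.1.1]{Ho}. For first
order operators it reads as follows. Let $Y$ be a smooth complex vector field and
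$\beta$ a smooth complex function on an open subset $V$ of Euclidean space.
Suppose that at some point a real covector vanishes on $Y$ but not on
$[Y,\overline Y]$. Then there is $f\in C_c^\infty(V)$ for which $Yv+\beta v=f$
has no distribution solution in $V$.

\begin{theorem}\label{twist}
Let $K$ be a Killing field without zeros on a closed Riemannian spin manifold
$M^3$, and let $\Sigma_r$ be closed two-sided embedded minimal surfaces
converging to $K^\perp$. If $\tau(x_0)>0$ and $\eps>0$, then the number of Dirac
eigenvalues of $\Sigma_r$ in $(\tau(x_0)-\eps,\tau(x_0)+\eps)$ tends to infinity.
\end{theorem}

\pf We work in a small coordinate ball around $x_0$ on which $\tau>0$. Put
$\nu=K/|K|$ and $Z=e_1+ie_2$. The endomorphism $\gamma(e_1)\gamma(e_2)$ of the
rank two bundle $\SM$ has eigenvalues $\pm i$, and its eigenlines are
interchanged by $\gamma(e_1)$. Choose a unit spinor field $\phi$ with
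$\gamma(e_1)\gamma(e_2)\phi=-i\phi$, and let $\phi'=\gamma(e_1)\phi$. Then
$\phi,\phi'$ is a unitary frame, and $\gamma(e_2)\phi=i\phi'$. Since
$\gamma(\nu)$ anticommutes with $\gamma(e_1)$ and $\gamma(e_2)$, there is a sign
$\eta=\pm1$ with
$$
\gamma(\nu)\phi=i\eta\,\phi,\qquad\gamma(\nu)\phi'=-i\eta\,\phi'.
$$

Write $\Db_{K^\perp}\phi=a\phi+b\phi'$, where $a$ and $b$ are smooth complex
functions. Because $K$ is a Killing field, the matrix
$\langle\nb_{e_k}\nu,e_l\rangle$ is skew-symmetric. Its entry
$t=\langle\nb_{e_1}\nu,e_2\rangle$ equals $\pm\tau$. Hence
\begin{align*}
2i\eta\,a\,\phi
&=\Db_{K^\perp}\big(\gamma(\nu)\phi\big)+\gamma(\nu)\Db_{K^\perp}\phi
=\sum_{l=1}^2\gamma(e_l)\gamma(\nb_{e_l}\nu)\phi\\
&=2t\,\gamma(e_1)\gamma(e_2)\phi=-2it\,\phi .
\end{align*}
So $a$ is real and $|a|=\tau$. By (\ref{leibniz}), for every complex function $u$,
\begin{equation}\label{lewy}
\Db_{K^\perp}(u\phi)=a\,u\,\phi+(Zu+bu)\,\phi' .
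\end{equation}

Let $\|\cdot\|$ be the norm of $L^2(\mu_K)$. We claim that every nonempty open
subset $V$ of the ball carries a function $u\in C_c^\infty(V)$ with
\begin{equation}\label{quasi}
\|Zu+bu\|<\frac\eps2\|u\| .
\end{equation}
Otherwise $\|u\|\le\frac2\eps\|(Z+b)u\|$ for all $u\in C_c^\infty(V)$. Then, for
each $f\in L^2(V)$, the linear functional $(Z+b)u\mapsto\int u\bar f\,d\mu_K$ is
well defined and bounded. The theorems of Hahn--Banach and Riesz give a solution
$v\in L^2(V)$ of the adjoint equation $(Z+b)^*v=f$. But $(Z+b)^*$ is
$-\overline Z$ plus a smooth function. The covector $\nu^\flat$ vanishes on
$\overline Z$, and it does not vanish on $[Z,\overline Z]=-2i[e_1,e_2]$, since
$\tau>0$. This contradicts H\"ormander's theorem and proves the claim.

Given $k$, choose $k$ disjoint nonempty open sets on which $|a-a(x_0)|<\eps/2$,
and in each of them a function $u_l$ satisfying (\ref{quasi}). By (\ref{lewy}),
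$$
\|\Db_{K^\perp}(u_l\phi)-a(x_0)u_l\phi\|<\eps\|u_l\phi\| .
$$
As the supports are disjoint, the span of the $u_l\phi$ satisfies (\ref{test})
with the constant $a(x_0)=\pm\tau(x_0)$. The theorem follows from Proposition
\ref{transfer} and the symmetry of the spectrum.

\qed

\begin{theorem}\label{dense}
There is a sequence of closed connected embedded minimal surfaces in the unit
sphere $S^3$ along which the number of Dirac eigenvalues in every nonempty open
interval of $\R$ tends to infinity.
\end{theorem}

\pf For $0<\kappa\le1$ take $K=Jz+\kappa Jw$. In the coordinates
$(e^{i\alpha}\cos\rho,e^{i\beta}\sin\rho)$ we have
$K^\flat=\cos^2\!\rho\,d\alpha+\kappa\sin^2\!\rho\,d\beta$, and so
$|K^\flat\wedge dK^\flat|=2\kappa$. Hence
$$
\tau=\frac{\kappa}{|z|^2+\kappa^2|w|^2},
$$
which takes all values in $[\kappa,1/\kappa]$. Let $r\ge2$ be an integer and put
$\kappa=1/r$. By Theorems \ref{limit} and \ref{twist} there is a closed embedded
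minimal surface with at least $r$ eigenvalues within distance $1/r$ of each of
the finitely many numbers $\pm l/r$, $1\le l\le r^2$. It is connected by
Frankel's theorem. These surfaces form the required sequence.

\qed

\begin{remark}
The proof shows that every $\kappa\in(0,1)$ gives counterexamples to the
spinorial Yau conjecture, since $\limsup\lambda_k\le\kappa$ along the
corresponding surfaces. For the Hopf field, $\kappa=1$, the twist is the constant
$1$, which is the eigenvalue coming from the Killing spinors.
\end{remark}

Our last application does not involve spinors. Marques, Neves and Song
\cite{MNS} proved that for a generic metric on a closed manifold of dimension
between $3$ and $7$ there is a sequence of embedded minimal hypersurfaces which
equidistributes on average. Their statement concerns the sum of the first $r$
area measures, and it does not apply to a prescribed metric. In the presence of a
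unit Killing field, no averaging or genericity is needed.

\begin{theorem}\label{equi}
Let $M^{n+1}$, $2\le n\le6$, be a closed connected Riemannian manifold with a
Killing field $K$ of length one. Then there are smooth closed embedded minimal
hypersurfaces $\Sigma_r$ such that
$$
\lim_{r\to\infty}\frac1{|\Sigma_r|}\int_{\Sigma_r}f\,d\Hn
=\frac1{\operatorname{vol}M}\int_Mf\,dM
$$
for every continuous function $f$ on $M$. If the Ricci curvature is positive,
they are connected. This is the case for the round spheres $S^3$, $S^5$, $S^7$,
and for all closed Sasaki--Einstein manifolds of these dimensions.
\end{theorem}

\pf Here $\mu_K$ is the volume measure. Apply Theorem \ref{limit}, and take in
(\ref{conv}) a function $F$ which depends only on the base point. Connectedness
follows from Frankel's theorem. A Sasaki--Einstein manifold has positive Ricci
curvature, and its Reeb field is a unit Killing field.

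\qed

\begin{remark}
For the Hopf field of $S^3$ every $d$ is admissible, and (\ref{area}) gives
$|\Sigma_d|=2\pi d+o(d)$. The tangent planes of $\Sigma_d$ converge in measure to
the standard contact structure. The quotient $\Sigma_d/G$ is a connected
one-sided surface in the lens space $L(2d,1)$, and every such surface has Euler
characteristic at most $2-d$ by \cite{BW}. Hence the genus of $\Sigma_d$ is at
least $(d-1)^2$.
\end{remark}

\end{document}
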